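\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\br}{\mathbf R}
\newcommand{\eps}{\varepsilon}
\newcommand{\mn}[1]{\Vert#1\Vert}
\newcommand{\w}[1]{\langle#1\rangle}
\newcommand{\ls}{\lesssim}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\wf}{\operatorname{WF}}
\newcommand{\id}{\operatorname{Id}}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{\mathcal E}
\newcommand{\tf}{\tilde f}

\begin{document}
\title[The optimal loss of derivatives]{On the optimal loss of derivatives for solvable systems of pseudodifferential operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

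The subject of this paper is the regularity of local solutions of $Pu=v$, where $P\in\Psi^m_{cl}(M)$ is an $N\times N$ system of classical pseudodifferential operators on a $C^\infty$ manifold. The system will be of principal type with constant characteristics, which includes all scalar operators of principal type.

Let $H_{(s)}$ be the $L^2$ Sobolev space, with norm $\mn\cdot_{(s)}$, and let $\mn\cdot$ be the $L^2$ norm. We call $P$ locally solvable at $x_0$ \emph{with a loss of $\kappa$ derivatives} if, for each $s$, the equation has a solution $u\in H_{(s+m-\kappa)}$ near $x_0$ for all $v$ in a subspace of finite codimension in $H_{(s)}$. Thus elliptic operators lose nothing and $\partial/\partial x_1$ loses one derivative. Microlocal solvability is understood as in \cite[Definition 26.4.3]{Ho}.

Nirenberg and Treves \cite{NT} conjectured that a scalar operator of principal type is solvable exactly when its principal symbol $q$ satisfies condition $(\Psi)$: for no smooth $a\ne0$ does $\im(aq)$ pass from negative to positive values along an oriented bicharacteristic of $\re(aq)$. The necessity is due to Moyer and H\"ormander, see \cite[Section 26.4]{Ho}. The sufficiency, with a loss of one derivative, was proved by Beals and Fefferman \cite{BF} for differential operators and by Lerner \cite{L2d} in two dimensions. In 1994 Lerner \cite{Lex} showed that a loss of one derivative is not attainable in general.

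Dencker \cite{DNT} proved the conjecture with a loss of $2$ derivatives, and then reduced the loss to $3/2+\eps$ in \cite{Dpisa}. Lerner \cite{Lcut} obtained $3/2$, and Dencker \cite{D} extended this to systems of principal type with constant characteristics. To our knowledge $3/2$ has remained the best exponent, also for scalar operators. Lerner suggested in \cite[Section 1.2]{Lcut} that the true loss is $1+\eps$, and pointed out that his method could not go below $3/2$.

We prove that the loss is $1+\eps$ for every $\eps>0$, both for scalar operators and for the systems of \cite{D}, see Theorem~\ref{main}. By Lerner's counterexample this range of exponents is optimal.

\section{Statement of results}

We use the terminology of \cite{D}. Let $P_m$ be the principal symbol of $P$.

\begin{defn}
The system $P$ is of \emph{principal type} at $w_0\in T^*M\setminus0$ if some directional derivative of $P_m$ induces a bijection from the kernel to the cokernel of $P_m(w_0)$. It has \emph{constant characteristics} near $w_0$ if the eigenvalues of $P_m$ close to $0$ have constant algebraic and geometric multiplicities near $w_0$.
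\end{defn}

Near a characteristic point such a system has a unique eigenvalue $q$ close to $0$. It is smooth and $dq\neq0$, see \cite[Proposition 2.10]{D}. Condition $(\Psi)$ for $P$ means condition $(\Psi)$ for $q$. For the local result we also need
\begin{equation}\label{nontrap}
q=0\implies\partial_\xi q\ne0 .
\end{equation}

\begin{thm}\label{main}
Let $P\in\Psi^m_{cl}(M)$ be an $N\times N$ system of principal type with constant characteristics near $w_0=(x_0,\xi_0)$, and assume that the Hamilton field of $q$ is not radial where $q=0$. Then $P$ is microlocally solvable near $w_0$ if and only if $(\Psi)$ holds near $w_0$. In that case, for every $\eps>0$ and compact $K\subset M$ there is a system $\mathcal R\in\Psi^\eps_{1,0}(M)$ with $w_0\notin\wf(\mathcal R)$ such that
\begin{equation}\label{mainest}
\mn u\le C\big(\mn{P^*u}_{(1+\eps-m)}+\mn{\mathcal Ru}+\mn u_{(-1)}\big),\qquad u\in C_0^\infty(K,\mathbf C^N).
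\end{equation}
If these hypotheses, $(\Psi)$ and \eqref{nontrap} hold near every point of $T^*_{x_0}M\setminus0$, then $\wf(\mathcal R)$ can be taken disjoint from $T^*_{x_0}M$, and $P$ is locally solvable at $x_0$ with a loss of $1+\eps$ derivatives.
\end{thm}

The equivalence is \cite[Theorem 2.7]{D}, where the estimate has $3/2$ in place of $1+\eps$. What is new is the exponent.

\begin{rem}
One cannot take $\eps=0$. Lerner \cite{Lex}, see also \cite[Theorem 2.1]{Licm}, constructed a first order scalar operator $P$ of principal type in $\br^3$ satisfying $(\Psi)$, and $u_k\in C_0^\infty$ with supports shrinking to a point, such that $\mn{u_k}=1$ and $\mn{P^*u_k}\to0$. The same functions work for $P\id_N$. Our neighborhoods depend on $\eps$, and we make no claim about losses on a logarithmic scale.
\end{rem}

In Section~\ref{apriori} we state a semiclassical estimate, and in Section~\ref{proof} we deduce the theorem from it. Sections~\ref{weights} and~\ref{wick} use the weights of Dencker and Lerner to factor the operator approximately as $\partial_t-\alpha\beta$, with $\alpha>0$ and $\beta$ nondecreasing in $t$. Squaring this operator gives an estimate with an unwanted weight. In Section~\ref{dist}, the main new part, we prove a Hardy inequality with almost the sharp constant, and in Section~\ref{lower} we use it to remove that weight up to an arbitrarily small power.

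Several older ideas enter. Monotone factors were used as multipliers in \cite{D96}. Weights controlled by a Hardy type inequality are familiar from the $\bar\partial$ equation \cite{DF,BC}. Tubes around Hamilton curves occur in the proof of subelliptic estimates in \cite[Chapter 27]{Ho}. The ascending chain argument in Lemma~\ref{doubling} goes back to Bautin \cite{Ba}, and the spectral multipliers in Proposition~\ref{trace} to \cite{NT}.

\section{The a priori estimates}\label{apriori}

Write $X=(x,\xi)\in\br^{2n}$, and let $f^w$ be the Weyl quantization of $f$. We consider real symbols $f(t,X)$, measurable in $t$, such that
\begin{equation}\label{psi}
f(t,X)>0\text{ and }s>t\implies f(s,X)\ge0 .
\end{equation}
The following is the main estimate. Its proof occupies Sections~\ref{weights}--\ref{lower}.

\begin{prop}\label{semi}
Let $0<\eps\le1/50$. Assume \eqref{psi} and that $|\partial_X^\gamma f|\le C_\gamma\lambda^{2-|\gamma|}$ for all $\gamma$. There are $T_0>0$ and $C$, depending only on $n$, $\eps$ and the $C_\gamma$, such that the following holds when $T\le T_0$ and $\lambda\ge\lambda_T$. If $u\in H^1((-T,T),L^2(\br^n))$ vanishes at $t=\pm T$ and
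\[
\partial_tu-f^wu=g+\lambda^{-1}\sum_j(\partial_{X_j}f)^wv_j,
\]
then, with $L^2$ norms in $(t,x)$,
\[
\mn u\le\lambda^{50\eps}\mn g+CT^{1/2}\sum_j\mn{v_j}.
\]
\end{prop}

The terms $v_j$ allow us to localize and to include matrix valued lower order terms. Let $\mn u_s=\mn{\w{D_x}^su}$ and
\begin{equation}\label{model}
P_0=(D_t+if^w)\id_N+F_0^w,
\end{equation}
where $f\in C^\infty(\br,S^1_{1,0}(\br^n))$ is real and satisfies \eqref{psi}, and $F_0\in C^\infty(\br,S^0_{1,0}(\br^n))$ is an $N\times N$ system.

\begin{prop}\label{hom}
Let $0<\eps\le1/2$ and let $\phi\in S^0_{1,0}(\br^n)$ be scalar. For small $T$ and all $u\in\mathcal S(\br^{n+1},\mathbf C^N)$ supported where $|t|\le T$,
\[
\mn{\phi^wu}\le C_T\big(\mn{\phi^wP_0u}_\eps+\mn u_{-1/2}\big)+CT^{1/2}\mn u,
\]
with $C$ independent of $T$.
\end{prop}

\begin{proof}
Solve $\partial_tE=iEF_0$, $E|_{t=0}=\id_N$, so that $E^{\pm1}\in C^\infty(\br,S^0_{1,0})$. Take a dyadic partition $\sum\phi_j(\xi)^2=1$ with $\w\xi\simeq\lambda_j^2$ on the support of $\phi_j$, and dyadic cutoffs $\psi_j(\xi)\ge0$ equal to $1$ near these supports. Put $f_j=\psi_jf$, $A_j=(\phi_jE)^w$ and $a_j=\phi_jE\phi$. Since $\partial_ta_j=ia_jF_0$, the calculus gives
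\[
(\partial_t-f_j^w)A_j\phi^w=iA_j\phi^wP_0+i\sum_k\big((\partial_{\xi_k}f_j)^w(\partial_{x_k}a_j)^w-(\partial_{x_k}f_j)^w(\partial_{\xi_k}a_j)^w\big)+S_j,
\]
where $\{\lambda_j^{2\eps}S_j\}_j\in\Psi^{\eps-1}_{1,0}$ with values in $\ell^2$.

In the symplectic coordinates $(\lambda_jx,\xi/\lambda_j)$ the symbol $f_j$ satisfies the hypotheses of Proposition~\ref{semi} with $\lambda=\lambda_j$. The sum has the form allowed there, the $v$'s being $(\partial_{x_k}a_j)^wu$ and $(\lambda_j^2\partial_{\xi_k}a_j)^wu$ up to constant factors. The squares of their norms add up to $O(\mn u^2)$. Apply Proposition~\ref{semi}, with $\eps/25$, to each component of $A_j\phi^wu$, square and sum over $j$. The finitely many terms with $\lambda_j<\lambda_T$ are bounded by $C_T\mn u_{-1/2}$. Finally, $\mn v^2\le C(\sum\mn{A_jv}^2+\mn v_{-1/2}^2)$ because $E$ is elliptic.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

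The necessity of $(\Psi)$ is proved in \cite{D}. For the estimate we may assume that $m=1$, $\eps\le1/2$ and that $w_0$ is characteristic.

We use the normal form of \cite[Proposition 4.1 and (4.2)]{D}. After multiplication by elliptic systems of order $0$ and conjugation with an elliptic Fourier integral operator, $P^*$ is microlocally the direct sum of an elliptic system and a system \eqref{model}. This holds in a conic neighborhood $\Gamma$ of $w_0$, which is now a point with $t=\tau=0$. Under \eqref{nontrap} the coordinates can be chosen with $t=0$ on the fiber over $x_0$. The elliptic block is harmless, so let $P^*=P_0$ in $\Gamma$.

Choose $\phi(x,\xi)$ and $\chi(\tau,\xi)$ of order $0$, with $\phi=1$ conically near the projection of $w_0$. For large $\xi$ let $\chi=1$ when $|\tau|\le c|\xi|$ and $\chi=0$ when $|\tau|\ge2c|\xi|$. Let $\chi_T(t)$ be supported in $|t|\le T$, with $0\le\chi_T\le1$ and $\chi_T=1$ near $0$. We take the supports so small that $\chi_T\phi\chi$ is supported in $\Gamma$. Apply Proposition~\ref{hom} to $\chi_T\chi(D)u$, using
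\[
\phi^wP_0\chi_T\chi(D)=\chi_T\phi^w\chi(D)P_0+(D_t\chi_T)\phi^w\chi(D)+\chi_T\phi^w[P_0,\chi(D)].
\]
These are pseudodifferential operators in $\br^{n+1}$ by \cite[Theorem 18.1.35]{Ho}. The last has order $0$, and $P_0$ is elliptic on its wave front set. The second is supported where $t\neq0$, as is $(1-\chi_T)\phi^w\chi(D)$. Hence
\begin{equation}\label{local}
\mn{\phi^w\chi(D)u}\le C_T\big(\mn{P^*u}_{(\eps)}+\mn{\mathcal R_Tu}+\mn u_{(-1/2)}\big)+CT^{1/2}\mn u,
\end{equation}
where $\mathcal R_T\in\Psi^\eps_{1,0}$ and $t\ne0$ on $\wf(\mathcal R_T)$. Neither $\phi^w\chi(D)$ nor $C$ depends on $T$.

Since $\phi^w\chi(D)$ is elliptic at $w_0$, we get \eqref{mainest} by taking $T$ small and interpolating $\mn u_{(-1/2)}$ between $\mn u$ and $\mn u_{(-1)}$. This gives microlocal solvability as in \cite{D}. In the local case we add finitely many estimates \eqref{local} and elliptic estimates, covering the fiber over $x_0$, before choosing $T$. Then $\wf(\mathcal R)$ avoids that fiber. Applying the result to a conjugate of $P$ by a scalar elliptic operator of order $s$, we obtain
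\[
\mn u_{(-s)}\le C\big(\mn{P^*u}_{(1+\eps-m-s)}+\mn u_{(-s-1)}\big)
\]
for $u$ supported near $x_0$. The last term is compact, so the Hahn--Banach theorem gives local solvability with a loss of $1+\eps$ derivatives. \qed

\section{The weights}\label{weights}

From now on $f$ and $\eps$ are as in Proposition~\ref{semi}, primes denote derivatives in $X$, and
\[
R=\lambda^\eps,\qquad L=\log\lambda,\qquad\w X=1+|X|.
\]
Constants $C$, also as exponents and in the notation $\ls$ and $\simeq$, depend only on $n$, $\eps$ and the $C_\gamma$, unless we say otherwise. We shall choose small numbers $\theta$ and $\eta$ depending on these data, then $T$ small, and finally $\lambda$ large. A fixed $t$ is often suppressed. A positive function $w$ is \emph{temperate} if $w(X)\ls w(Y)\w{X-Y}^C$, and \emph{moderate} if $w(X)\ls w(Y)e^{C|X-Y|}$, uniformly in $t$. By Taylor's formula, if $w\ge0$ and $|w''|\le A$ in the ball $B(X,s)$, then
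\begin{equation}\label{glaeser}
|w'(X)|\le w(X)/\tau+A\tau,\qquad0<\tau\le s .
\end{equation}

We quote the following from \cite[Section 5]{D}, in particular Propositions 5.5, 5.6, 5.8, 5.9 and 5.11 there, which rest on \cite{DNT,Lcut}. In the notation of \cite{D} we have $h=\lambda^{-2}$, $\delta=\delta_0$, $\ell=H^{-1/2}$, $b=MH$ and $\varrho=\varrho_T$. As there, we assume $|f'|\le\lambda$ after multiplying $\lambda$ by a constant.

\begin{prop}\label{DL}
There are a constant $c_0>0$ and functions $\delta,\ell,b,m,\varrho$ on $[-T,T]\times\br^{2n}$ with these properties.
\begin{enumerate}
\item[(i)] $\delta$ is nondecreasing in $t$ and $1$-Lipschitz in $X$, $\delta f\ge0$ and $|\delta|\le\lambda$. Where $|\delta|<\lambda$, it is the signed distance to the set $\{\delta(t,\cdot)=0\}$, on which $f$ vanishes.
\item[(ii)] $\ell$ and $b$ are temperate and vary by bounded factors in $B(X,c_0\ell)$. Also $\w\delta\le\ell\le3\lambda$, $\ell/\lambda\le b\ls1$ and $|f^{(j)}|\ls b\ell^{2-j}$.
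\item[(iii)] If $\w\delta\le c_0\ell$ at $X$, then $f=a\delta$ in $B(X,c_0\ell)$, where $a$ and $\delta$ are smooth, $a\simeq b\ell$, $|a'|\ls b$, $|\delta'|=1$ and $|\delta''|\ls1/\ell$.
\item[(iv)] $m$ is temperate, $b\w\delta^2/\ell\ls m\le\w\delta^2/2\ell$, and for $t_1\le t\le t_2$
\[
m(t)\le\delta(t_2)-\delta(t_1)+\max_j\w{\delta(t_j)}^2/\ell(t_j).
\]
\item[(v)] $\varrho$ is uniformly Lipschitz in $X$, $|\varrho|\le m$, and $\delta+\varrho-\frac1{2T}\int_0^tm\,ds$ is nondecreasing in $t$.
\end{enumerate}
\end{prop}

In particular $m\gtrsim\w\delta^2/\lambda$. Let $f_X$ be the affine Taylor polynomial of $f$ at $X$, and $\tf=f-\Delta_Xf/4$. Since $|f'''|\ls1/\lambda\le b/\ell$,
\begin{equation}\label{taylor}
|f(Y)-f_X(Y)|+|\tf(Y)-f_X(Y)|+|f'(Y)-f'(X)|\ls b(X)\w{X-Y}^3 .
\end{equation}
Define $a=f/\delta$ where $\delta\ne0$ and $a=|f'|$ where $\delta=0$. This agrees with (iii). Put
\[
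\alpha_0=a+m/\w\delta^2,\qquad E_0=(\alpha_0m)^{1/2}.
\]

\begin{lem}\label{fact0}
The function $\alpha_0$ is temperate, $\alpha_0\ls\lambda$, and
\begin{gather}
b+\big||f'|-\alpha_0\big|\ls E_0\ls\w\delta,\label{E0}\\
|f(Y)-\alpha_0(X)\delta(Y)|\ls E_0(X)\w{X-Y}^3.\label{f0}
\end{gather}
\end{lem}

\begin{proof}
We have $a\ls b\ell$. This follows from the mean value theorem if $|\delta|<\lambda$, and from $|f|\ls b\ell^2$ otherwise. Thus $\alpha_0\ls\lambda$, and $E_0\ls\w\delta$ by (iv). Since $m/\w\delta\le E_0$, it suffices to prove the remaining inequalities with $a$ in place of $\alpha_0$.

If $\w\delta\le c_0\ell$ at $X$, then $E_0\gtrsim b\w\delta$ by (iii) and (iv). As $f'=a\delta'+\delta a'$, we get \eqref{E0}. For $|X-Y|\le c_0\ell$ we have $f(Y)-a(X)\delta(Y)=(a(Y)-a(X))\delta(Y)$, which gives \eqref{f0}. For larger $|X-Y|$ both terms are $O(b\w{X-Y}^3)$.

If $\w\delta>c_0\ell$, then $m\gtrsim b\w\delta\gtrsim a$, so $a+b\ls E_0$. When $|\delta|\le1$ we have $|f'|\ls b$. When $|\delta|>1$, the sign of $f$ is constant in $B(X,|\delta|)$, and \eqref{glaeser} gives $|f'|\ls a+(ab|\delta|)^{1/2}\ls E_0$. This proves \eqref{E0}, and \eqref{f0} follows from \eqref{taylor} since $f(X)=a(X)\delta(X)$.

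It remains to show $a(Y)\ls\alpha_0(X)\w{X-Y}^C$. If $|\delta(Y)|\ge1$, divide \eqref{f0} by $\delta(Y)$ and use $E_0\le\alpha_0\w\delta$. If $|\delta(Y)|<1$, use $a\ls b\ell$ at $Y$ and $b\ell\ls\alpha_0\w\delta^2$ at $X$, which holds in both cases above.
\end{proof}

Next we truncate and smooth the monotone factor. For $0<\theta\le1/4$ let
\begin{gather*}
\beta_0=\delta+\theta\varrho,\qquad p=\min(1,R^3/|\beta_0|)^{1-\eps},\qquad\beta_1=p\beta_0,\\
\beta=\beta_1*ce^{-|X|},\qquad\alpha=\alpha_0/p,\qquad m_1=pm,
\end{gather*}
where the kernel has integral $1$. Then $\w{\beta_0}\simeq\w\delta$, and $p=1$ where $|\delta|\le R^3/2$. The functions $p$, $\alpha$, $m_1$ are temperate, and
\[
\alpha m_1=E_0^2,\qquad m_1\gtrsim1/\lambda,\qquad1\ls p\w\delta\ls R^4,\qquad|\beta|\ls R^4.
\]
As a function of $\beta_0$, the derivative of $\beta_1$ lies between $\eps p$ and $p$. Also $\beta_0=(1-\theta)\delta+\theta(\delta+\varrho)$. Hence $\beta$ is nondecreasing in $t$, and the measures $d\beta(\cdot,X)$ on $(-T,T)$ satisfy
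\begin{equation}\label{dbeta}
d\beta(\cdot,X)\le e^{|X-Y|}d\beta(\cdot,Y),\qquad d\beta\gtrsim\theta T^{-1}m_1\,dt .
\end{equation}
If $t_1<t_2$ and $|\delta(t_j,X)|\le2L^2$ for $j=1,2$, we also get
\begin{equation}\label{flux}
\beta(t_2,X)-\beta(t_1,X)\gtrsim\int_{B(X,1)}(\delta(t_2,Y)-\delta(t_1,Y))\,dY .
\end{equation}

\begin{lem}\label{fact}
With $E=E_0+\theta\alpha m_1+\alpha p\,1_{\{|\delta|\ge R^3/4\}}$ we have
\begin{align}
|\beta(Y)-\beta_1(X)|&\ls p(X)\w{X-Y}^C,\label{blip}\\
|f_X(Y)-\alpha(X)\beta(Y)|&\ls E(X)\w{X-Y}^C.\label{f1}
\end{align}
\end{lem}

\begin{proof}
The convolution preserves affine functions, so we may replace $\beta$ by $\beta_1$. Then \eqref{blip} holds because $|\beta_1'|\ls p$. Write
\[
\alpha(X)\beta_1(Y)=\alpha_0(X)\delta(Y)+\theta\alpha_0(X)\varrho(Y)+\alpha(X)(p(Y)-p(X))\beta_0(Y).
\]
The first term is handled by \eqref{f0} and \eqref{taylor}, and the second by $|\varrho|\le m$. The third is $O(\alpha p(X)\w{X-Y}^C)$, because
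\[
(p(Y)-p(X))\beta_0(Y)=\beta_1(Y)-\beta_1(X)-p(X)(\beta_0(Y)-\beta_0(X)).
\]
If $|\delta(X)|<R^3/4$, it vanishes unless $|X-Y|\ge R^3/4$. In that case $\alpha p\ls\lambda\ls\lambda^2E_0\ls E_0\w{X-Y}^{1/\eps}$.
\end{proof}

\section{The Wick quantization}\label{wick}

Let $\W:L^2(\br^n)\to L^2(\br^{2n})$ be the isometry given by scalar products with Gaussian coherent states, see \cite{Lcoh}. The projection $\Pi=\W\W^*$ has a kernel of modulus $(2\pi)^{-n}e^{-|X-Y|^2/4}$. The Wick operator $g^{Wick}=\W^*g\W$ has Weyl symbol $e^{\Delta/4}g$. With $F=\tf^{Wick}$, the Calder\'on--Vaillancourt theorem therefore gives
\begin{equation}\label{ww}
\mn{f^w-F}\ls\lambda^{-2},\qquad\mn{(\partial_{X_j}f)^w-(\partial_{X_j}f)^{Wick}}\ls\lambda^{-1}.
\end{equation}
We work in $L^2(\br^{2n})$ and write $\Pi_g=\Pi g\Pi$, so that $\W F=\Pi_{\tf}\W$. Put
\[
U^*(X)=\int e^{-c|X-Y|^2}|U(Y)|\,dY,
\]
where $c>0$ may decrease from one occurrence to the next. Moderate weights $w$ can be moved in and out of $U^*$, and $\mn{wU^*}\ls\mn{wU}$. If $U=\Pi U$ then $|U|\ls U^*$, and for $k>0$ with $|k'|\ls k/R$ we have
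\begin{equation}\label{proj}
|\Pi(kU)-kU|\ls R^{-1}kU^* .
\end{equation}

\begin{lem}\label{calc}
Let $U=\Pi U$, let $k$ be as in \eqref{proj}, and let $\vartheta$ be supported in $S$ with $|\vartheta|+|\vartheta'|\ls1$. Then
\begin{align}
|\Pi_{\tf}U-\alpha\Pi_\beta U|&\ls EU^*,\label{c1}\\
\big|H_f|U|\big|&\ls\alpha|\Pi_\beta U|+EU^*,\label{c2}\\
\alpha|\Pi_\beta(kU)-k\Pi_\beta U|&\ls R^{-1}\alpha k(\Pi_\beta U)^*+(UH_fk)^*+EkU^*,\label{c3}\\
|[\Pi_{\tf},\Pi_\vartheta]U|&\ls(UH_f\vartheta)^*+(b1_SU^*)^*.\label{c4}
\end{align}
\end{lem}

\begin{proof}
Fix the point $X$ at which we estimate, and let $g=f_X$. Then \eqref{c1} follows from \eqref{taylor} and \eqref{f1}.

As $g$ is affine, $e^{i\tau g^w}$ translates coherent states along $H_g$, up to phase factors. So $\W$ intertwines it with a unitary group of translations and phase factors on $L^2(\br^{2n})$. The generator $D_g$ of that group is $\pm iH_g$ plus a real function. It commutes with $\Pi$ and equals $\Pi_g$ on the range of $\Pi$. Consequently
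\[
\big|H_g|U|\big|\le|\Pi_gU|,\qquad\Pi_g(kU)=\Pi(k\Pi_gU)\pm i\Pi(UH_gk),
\]
and the same identity holds for $\vartheta$. Since $H_g=H_f$ at $X$, the inequality and \eqref{f1} give \eqref{c2}.

In the identity we replace $g$ by $\alpha(X)\beta$ in both occurrences of $\Pi_g$, and $H_gk$ by $H_fk$. By \eqref{f1} and \eqref{taylor} the error at $X$ is $O(EkU^*)$. Applying \eqref{proj} to $\Pi_\beta U$ gives \eqref{c3}. For \eqref{c4} we use the identity for $\vartheta$ and replace $g$ by $\tf$, which costs $O((b1_SU^*)^*)$ by \eqref{taylor}.
\end{proof}

\section{The Hardy inequality}\label{dist}

For fixed $X$ we measure time by $\sigma_X=\alpha(t,X)\,dt$, and denote the corresponding distance by $\sigma_X(s,t)$. Let $\mu_X$ be the sum of $d\beta(\cdot,X)$, the measure $1_{\{|\delta|\ge L^2\}}\sigma_X$, and unit masses at $\pm T$. For $\omega\ge0$, absolutely continuous in $t$ and locally Lipschitz in $X$, put
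\[
\E(\omega)=\iint\alpha^{-1}\big(|\partial_t\omega|^2+|H_f\omega|^2\big)\,dt\,dX+\iint\omega^2\,d\mu_X\,dX .
\]
We construct a function $d$ which is almost as large as the distance to the nearest time where this energy forces $\omega$ to be small. Let $d_0=R^{21}$ and $d_1=\lambda^{1-\eps}$.

\begin{prop}\label{hardy}
Let $\eta>0$ be small. For small $T$ and large $\lambda$ there is a Lipschitz function $d(t,X)\in[d_0,d_1]$, equal to $d_0$ at $t=\pm T$, with the following properties.
\begin{enumerate}
\item[(a)] $|\partial_td|\le\min(\alpha,|f'|)$, $|d'|\ls d/R$ and $|H_fd|\le2\eta|f'|+Cbd$.
\item[(b)] If $d(t,X)>d_0$, $\big|\int_t^s|f'(\tau,X)|\,d\tau\big|\le d(t,X)/2$ and $|Y-X|\le R$, then
\[
|\delta(s,Y)|\ls R^2,\qquad m(s,Y)+|\beta(s,Y)-\beta(t,Y)|\ls R^4/d(t,X).
\]
\item[(c)] With $D=\{d<d_1\}$ we have $\mn{1_Dd^{-1/2}\omega}^2\ls T\E(\omega)$ and
\[
\mn{1_D\alpha^{1/2}\omega/d}\le2(1+3\eta)\mn{\alpha^{-1/2}\partial_t\omega}+C\eta\,\E(\omega)^{1/2}.
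\]
\end{enumerate}
\end{prop}

For $r\ge d_0$ we call $(t,X)$ \emph{$r$-regular} if $|\delta|\le2L^2$ and $|f'|\ge rT^{-1/4}$ there. Then $\ell\gtrsim rT^{-1/4}$. Since $T^{1/4}\ll\eta$, Proposition~\ref{DL}(iii) applies in $B(X,4r/\eta)$, and in this ball
\begin{equation}\label{reg}
|\delta''|\ls1/\ell\ls T^{1/4}/r,\qquad a\simeq|f'|\simeq|f'(t,X)|.
\end{equation}
Let $\gamma_{t,X}(x)$, $|x|\le2r/\eta$, be the integral curve of $H_f/|f'|$ starting at $X$. Along it $f$ is constant, so $|\delta|\ls L^2$. Thus $\alpha\simeq|f'|$ on the curve by \eqref{E0}, and its tangent is $H_\delta+O(L^2T^{1/4}/r)$.

\begin{defn}
A \emph{tube} consists of $r\in[d_0,d_1]$, a point $X_0$, and times $t_-<t_+$ such that $(t_\pm,X_0)$ are $r$-regular and
\[
W=\delta(t_+,\cdot)-\delta(t_-,\cdot)\le R^{1/2}/r\quad\text{on }\gamma=\gamma_{t_-,X_0},\quad|x|\le2r/\eta.
\]
Let $\underline a(t)=(|f'(t,X_0)|-C_0r/\eta)_+$. By \eqref{E0} we can fix $C_0$ so that $\underline a\le\min(\alpha,|f'|)$ in $[t_-,t_+]\times B(X_0,4r/\eta)$. Put
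\[
z(t)=\min\Big(2r,\int_{t_-}^t\underline a,\int_t^{t_+}\underline a\Big)
\]
in $[t_-,t_+]$, and $z=0$ elsewhere. The \emph{profiles} of the tube are
\[
g_x(t,Y)=(z(t)-\eta|x|)_+\big(1+|Y-\gamma(x)|/R\big)^{-1-1/\eps},\qquad|x|\le2r/\eta .
\]
We define $d=\min(d_1,\max(d_0,\sup g_x))$, the supremum being over all profiles of all tubes.
\end{defn}

\begin{proof}[Proof of Proposition~\ref{hardy}(a) and (b)]
If $g_x(t,Y)>d_0$, then $|Y-\gamma(x)|\le R^2$. The first two bounds in (a) therefore hold for each $\max(d_0,g_x)$, and so for $d$.

Let $\kappa=T^{1/4}+R^{-1/2}$. Since $W\ge0$, \eqref{glaeser} with $\tau=1$ gives $|W'|\ls R^{1/2}/r$ on $\gamma$. By \eqref{reg}, if $|Y-\gamma(x)|\le s$ and $R\le s\le2R^2$, then
\begin{equation}\label{Wb}
W(Y)\ls\kappa s^2/r,\qquad|\delta(t,Y)|\ls s\quad(t_-\le t\le t_+).
\end{equation}
We claim that for such $Y$, $s$ and $t$,
\begin{equation}\label{align}
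H_f(t,Y)=|f'|\gamma'(x)+O\big(s(b+\kappa|f'|/r)\big),
\end{equation}
where $b$ and $f'$ are taken at $(t,Y)$. If $\ell(t,Y)\ls s$, this is trivial, as $|f'|\ls b\ell$. Otherwise Proposition~\ref{DL}(iii) applies at time $t$ in $B(Y,s)$. The function $\delta(t)-\delta(t_-)$ lies between $0$ and $W$. By \eqref{glaeser} with $\tau=s$, its gradient at $Y$ is $O(\kappa s/r+s/\ell)$. Moreover, $H_{\delta(t_-)}(Y)=\gamma'(x)+O(\kappa s/r)$ and $H_f=|f'|H_\delta+O(bs)$. This proves \eqref{align}.

Now let $g_x(t,Y)>d_0$ and take $s=R+|Y-\gamma(x)|$. Move $Y$ by $\tau H_f$ and $x$ by $\tau|f'|$. Since $g_x\le2r$, \eqref{align} gives
\[
g_{x+\tau|f'|}(t,Y+\tau H_f)\ge g_x(t,Y)-|\tau|\big((\eta+C\kappa)|f'|+Cbg_x(t,Y)\big)-O(\tau^2),
\]
with a remainder that is uniform for fixed $\lambda$. Taking the supremum, we obtain the last bound in (a), almost everywhere on each integral curve of $H_f$.

For (b), choose a profile with $g_x(t,X)>\max(d_0,d(t,X)/2)$. Then $r\ge d(t,X)/4$. Also $s\in[t_-,t_+]$, because $\underline a\le|f'(\cdot,X)|$. In $[t_-,t_+]\times B(\gamma(x),2R^2)$ we have $|\delta|\ls R^2$ and $W\ls R^4/r$ by \eqref{Wb}. Hence $m\ls R^4/r$ there by Proposition~\ref{DL}(iv), and $\beta_1=\beta_0$ increases by $O(R^4/r)$. Points outside this ball contribute $O(\lambda^{-1})$ to the convolution defining $\beta(\cdot,Y)$.
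\end{proof}

The next lemma is the reason for the upper bound $d_1$. Below this scale the symbol is essentially a polynomial.

\begin{lem}\label{doubling}
Let $d_0\le r\le d_1$, let $t_1<t_2$, and assume that both $(t_j,X)$ are $r$-regular. Put $W=\delta(t_2)-\delta(t_1)$ and $\gamma=\gamma_{t_1,X}$. If $W\circ\gamma\le C_1/r$ on a subset of $[-2r/\eta,2r/\eta]$ of measure at least $r/C_1$, then $W\circ\gamma\le C_2L^4/r$ on the whole interval. Here $C_2$ also depends on $C_1$ and $\eta$.
\end{lem}

\begin{proof}
Let $f_j=f(t_j,\cdot)$ and $q=f_2/|f_2'|-f_1/|f_1'|$. By Proposition~\ref{DL}(iii), $f_j/|f_j'|=\delta(t_j)+O(\delta(t_j)^2T^{1/4}/r)$. On $\gamma$ we have $|\delta(t_1)|\ls L^2$ and $W\ls r/\eta$, so $|W-q|\le W/2+CL^4/r$. It suffices to prove that
\begin{equation}\label{remez}
\sup|q\circ\gamma|\le C\big(\sup\nolimits_S|q\circ\gamma|+1/r\big)\quad\text{if }|S|\ge r/C_1 .
\end{equation}

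Put $r_1=2r/\eta$ and $g_j(y)=f_j(X+r_1y)/(r_1|f_j'(X)|)$ for $|y|\le2$. Then $g_j(0)$ is bounded, $|g_j'(0)|=1$, and $|g_j^{(i)}|\ls T^{1/4}\eta^{-1}(r_1/\lambda)^{i-2}$ for $i\ge2$. As $r\le\lambda^{1-\eps}$, each $g_j$ differs from its Taylor polynomial of a fixed degree $k\ge1+2/\eps$ by $O(\lambda^{-2})$ in $C^2$. Replacing $g_j$ by this polynomial changes $q\circ\gamma$ by $O(r_1\lambda^{-2})=O(1/r)$. So we may assume that the $g_j$ are polynomials of degree at most $k$ with bounded coefficients, and that $|g_j'|\ge1/2$.

Regard $y$, $z_j=1/|g_j'(y)|$ and the coefficients of $g_1,g_2$ as independent variables. The rescaled curve is an orbit of the polynomial vector field $\Xi$ given by
\[
\dot y=z_1H_{g_1}(y),\qquad\dot z_j=-z_j^3\,g_j'\cdot g_j''\dot y,
\]
the coefficients being constant. Also $q/r_1$ is the polynomial $Q=z_2g_2-z_1g_1$. By Hilbert's basis theorem, $\Xi^\nu Q=\sum_{i<\nu}c_i\Xi^iQ$ for some $\nu$ and polynomials $c_i$ depending only on $n$ and $k$. Thus the restriction $h$ of $Q$ to the orbit solves a linear equation $h^{(\nu)}=\sum_{i<\nu}c_ih^{(i)}$ on $[-1,1]$, with uniformly bounded coefficients.

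If \eqref{remez} failed, there would be a sequence of such solutions with $\sup|h|=1$, tending to $0$ on sets whose measure is bounded below. By interpolation it is bounded in $C^\nu$. A subsequence converges in $C^{\nu-1}$ to a nonzero solution of an equation with bounded measurable coefficients, which vanishes on a set of positive measure. At an accumulation point of its zeros all derivatives of order less than $\nu$ vanish, by Rolle's theorem. This contradicts uniqueness.
\end{proof}

Put $\rho=\eta^2d$ and
\[
J_j(t,X)=\{s\in[-T,T]:\sigma_X(s,t)\le j\rho(t,X)\}.
\]
Note that $\rho$ is $\eta^2$-Lipschitz with respect to $\sigma_X$. We call $(t,X)$ \emph{regular} if it is $(d(t,X)/\eta)$-regular. In that case (a) shows that $d$ is $1$-Lipschitz on $\gamma_{t,X}$ for $|x|\le\rho(t,X)$, so $\rho$ varies there by at most $\eta^2\rho(t,X)$. Define three sets of points $(t,X)$:
\begin{itemize}
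\item $\Omega_1$ is the set where $\mu_X(J_{10})\ge1/\rho$.
\item $\Omega_2$ is the set of regular points such that $(t,\gamma_{t,X}(x))\in\Omega_1$ for a set of $x\in[-\rho,\rho]$ of measure at least $\rho$.
\item $\Omega$ is the union of $\Omega_1$ and the set where $\sigma_X\{s\in J_1:(s,X)\in\Omega_2\}\ge\rho/2$.
\end{itemize}
Let $\Omega_X=\{t:(t,X)\in\Omega\}$. It contains $\pm T$. We have
\begin{equation}\label{notom}
(t,X)\notin\Omega_1\implies\pm T\notin J_{10}\ \text{ and }\ |\delta(\cdot,X)|\le2L^2\text{ on }J_{10}.
\end{equation}
Indeed, $\mu_X(J_{10})<1$, so $J_{10}$ avoids $\pm T$ and has $\sigma_X$ measure $20\rho$. Hence $|\delta|<L^2$ somewhere in $J_{10}$. Finally, $\beta$ varies by less than $1$ in $J_{10}$, and $|\beta-\beta_1|\ls1$.

\begin{lem}\label{near}
If $d(t_0,X)<d_1$, then the $\sigma_X$ distance from $t_0$ to $\Omega_X$ is at most $(1+3\eta)d(t_0,X)$.
\end{lem}

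\begin{proof}
Let $r=d(t_0,X)$ and $I=\{t:\sigma_X(t,t_0)\le(1+\eta)r\}$. We show that $I$ contains a point of $\Omega_X$ or a point where $d<\eta r$. In the second case we repeat the argument from that point. The process stops since $d\ge d_0$, and the total distance is at most $(1+\eta)r/(1-\eta)$, which proves the lemma.

Assume then that $I\cap\Omega_X=\emptyset$ and $d\ge\eta r$ on $I$. We shall construct a tube which shows that $d(t_0,X)>r$.

By \eqref{notom} and \eqref{E0}, $\alpha=|f'|+O(L^2)$ on $J_1(t,X)$ for every $t\in I$. The times in $J_1$ that are not regular therefore have $\sigma_X$ measure $O(T^{3/4}d/\eta)\ll\rho$. Since $t\notin\Omega_X$, the interval $J_1$ contains a regular time outside $\Omega_2$. So we can choose such times $t_1<\dots<t_\nu$ in $I$, with
\[
\rho(t_i,X)/2\le\sigma_X(t_i,t_{i+1})\le4\rho(t_i,X),
\]
and with $t_1$, $t_\nu$ within $\sigma_X$ distance $C\eta^2r$ of the ends of $I$. Here $\nu\ls\eta^{-3}$, and all $(t_i,X)$ are $r$-regular. Put $\gamma_i=\gamma_{t_i,X}$ and $W_i=\delta(t_{i+1})-\delta(t_i)$.

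Fix $i<\nu$ and write $\rho=\rho(t_i,X)$. For a set of $x\in[-\rho,\rho]$ of measure at least $\rho$, the point $Y=\gamma_i(x)$ satisfies $(t_i,Y)\notin\Omega_1$. On $J_{10}(t_i,Y)\cap I$ we have $\alpha(\cdot,Y)\le\alpha(\cdot,X)+C\rho$, by \eqref{notom}, \eqref{E0} and $|f''|\ls1$. Thus $t_{i+1}\in J_{10}(t_i,Y)$, for otherwise $9\rho\le4\rho+CT\rho$. It follows that $\beta(t_{i+1},Y)-\beta(t_i,Y)\le2/\rho$. By \eqref{flux} and $|W_i''|\ls1/r$, we get $W_i(Y)\ls1/(\eta^3r)$.

In the next paragraph constants and exponents may depend on $\eta$. Lemma~\ref{doubling} gives $W_i\le L^C/r$ on all of $\gamma_i$, for $|x|\le2r/\eta$. We prove by induction that $\delta(t_i)-\delta(t_1)\le L^C/r$ on $\gamma_1$. If this holds for $i$, then the gradient of $\delta(t_i)-\delta(t_1)$ is also $O(L^C/r)$ on $\gamma_1$, by \eqref{glaeser}. So the fields $H_f/|f'|$ at times $t_1$ and $t_i$ differ by $O(L^C/r)$ on $\gamma_1$. They have Lipschitz constants $O(1/r)$, and Gronwall's lemma gives $|\gamma_1(x)-\gamma_i(x)|\le L^C$. Since $|W_i'|\le L^C/r$ on $\gamma_i$ by \eqref{glaeser}, Taylor's formula gives $W_i\le L^C/r$ on $\gamma_1$, with a larger $C$. This completes the induction, which has a bounded number of steps.

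For large $\lambda$ we have $L^C\le R^{1/2}$, so $(r,X,t_1,t_\nu)$ is a tube. Its profile with $x=0$ has the value
\[
z(t_0)\ge(1+\eta)r-C\eta^2r-CTr/\eta>r
\]
at $(t_0,X)$, where $C$ is again independent of $\eta$. As $r<d_1$, this contradicts $d(t_0,X)=r$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hardy}(c)]
Let $e_X$ be the measure $\alpha^{-1}|\partial_t\omega|^2dt+\omega^2d\mu_X$. For $s\in J_{10}(t,X)$ the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
\omega(t,X)^2\le2\omega(s,X)^2+20\rho\int_{J_{10}}\alpha^{-1}|\partial_t\omega|^2dt .
\end{equation}
On $\Omega_1$ we average this with respect to $\mu_X$, and get $\omega^2\ls\rho\,e_X(J_{10})$. Since $\rho$ varies slowly, Fubini's theorem gives $\iint_{\Omega_1}\alpha\omega^2/\rho^2\ls\E(\omega)$.

On $\Omega_2$ we compare $\omega(t,X)$ with its values at the points of $\gamma_{t,X}$ that belong to $\Omega_1$. Since $\alpha\simeq|f'|$ and $\rho$ are constant up to bounded factors on the curve, we find
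\[
\frac{\alpha\omega^2}{\rho^2}(t,X)\ls\frac1\rho\int_{-\rho}^\rho\Big(1_{\Omega_1}\frac{\alpha\omega^2}{\rho^2}+\frac{|H_f\omega|^2}\alpha\Big)(t,\gamma_{t,X}(x))\,dx .
\]
The flow of $H_f/|f'|$ preserves $|f'|\,dX$, so its Jacobian is bounded above and below here. Changing variables for fixed $t$ and $x$, we obtain $\iint_{\Omega_2}\alpha\omega^2/\rho^2\ls\E(\omega)$.

Let $e'_X=e_X+1_{\Omega_2}\omega^2\rho^{-2}\sigma_X$, with total mass $|e'_X|$. Then $\int|e'_X|\,dX\ls\E(\omega)$. On $\Omega\setminus\Omega_1$ we average \eqref{cs} with respect to $\sigma_X$ over the times of $J_1$ in $\Omega_2$. By continuity it follows that
\begin{equation}\label{small}
\omega(t,X)^2\ls\eta^2d(t,X)\,e'_X(J_{11}(t,X)),\qquad t\in\overline\Omega_X .
\end{equation}

Fix $X$. For $(t,X)\in D$ let $t'$ be a nearest point of $\overline\Omega_X$. By Lemma~\ref{near}, $\sigma_X(t,t')\le(1+3\eta)d(t)$, so $d(t')\le3d(t)$. Hence $\omega(t)^2\ls d(t)|e'_X|$, which gives the first inequality in (c).

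For the second, apply the classical Hardy inequality on each half of each interval complementary to $\overline\Omega_X$. It gives
\[
\int_D\frac{|\omega(t)-\omega(t')|^2}{d(t)^2}\,d\sigma_X(t)\le4(1+3\eta)^2\int\alpha^{-1}|\partial_t\omega|^2dt .
\]
If $s\in J_{11}(t')$, then $d(s)\simeq d(t')$ and $d(t)\gtrsim d(s)+\sigma_X(s,t)$. So \eqref{small} gives
\[
\int_D\frac{\omega(t')^2}{d(t)^2}\,d\sigma_X(t)\ls\eta^2\iint\frac{d(s)\,d\sigma_X(t)}{(d(s)+\sigma_X(s,t))^2}\,de'_X(s)\ls\eta^2|e'_X| .
\]
Integrate in $X$ and use the triangle inequality.
\end{proof}

\section{The lower bounds}\label{lower}

Put $k=d^{1/2-\eps}$ and $k_1=d_1^{1/2-\eps}$. The first estimate applies to right hand sides that are square integrable with the weight $k^2/\alpha$.

\begin{prop}\label{bulk}
One can fix $\theta$ and $\eta$ so that the following holds for small $T$ and large $\lambda$. If $u\in H^1((-T,T),L^2)$, $U=\W u$ and $\partial_tU=\Pi_{\tf}U+G$, then
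\[
k_1\lambda^{-1/2}\mn u\ls T^{1/2}\big(\mn{\alpha^{-1/2}kG}+\mathcal B\big),\qquad\mathcal B=R^{21}(\mn{u(T)}+\mn{u(-T)}).
\]
\end{prop}

\begin{proof}
Let $V=kU$, $\omega=|V|$, and
\begin{gather*}
A^2=\mn{\alpha^{-1/2}\partial_tV}^2+\mn{\alpha^{1/2}k\Pi_\beta U}^2+\tfrac12\iint\omega^2\,d\beta\,dX,\\
A_m=\mn{m_1^{1/2}\omega},\qquad Z=\mn{1_D\alpha^{1/2}\omega/d}.
\end{gather*}
These quantities are finite, and $A_m\ls(T/\theta)^{1/2}A\ls A$ by \eqref{dbeta}.

We first control the error $E$. The weight $\zeta=m/\w\delta+\exp(-(L^2-|\delta|)_+)$ is bounded and moderate. Put $e=p\w\delta\zeta$. By \eqref{blip} we have $p\w\delta|U|\ls|\Pi_\beta U|+pU^*$, so
\[
\mn{\alpha^{1/2}e\omega}\ls A+\mn{\alpha^{1/2}p\zeta\omega}.
\]
Now $\alpha^{1/2}p\zeta\ls m_1^{1/2}+\alpha^{1/2}e/L$. For the first term of $\zeta$ this follows from $E_0\ls\w\delta$. For the second it is clear where $\w\delta\ge L$, and elsewhere that term is smaller than any power of $1/\lambda$. Thus $\mn{\alpha^{1/2}e\omega}\ls A$. Since $E\ls E_0+\theta\alpha e$ for large $\lambda$, we get
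\begin{equation}\label{e1}
\mn{\alpha^{-1/2}EkU^*}\ls A_m+\theta A .
\end{equation}
By Proposition~\ref{hardy}(a) and \eqref{E0}, and since $k$ is constant outside $D$,
\begin{equation}\label{e2}
\mn{\alpha^{-1/2}U\partial_tk}\le(\tfrac12-\eps)Z,\qquad\mn{\alpha^{-1/2}UH_fk}\ls\eta Z+A_m .
\end{equation}
We have $|\partial_t\omega|\le|\partial_tV|$, and $e\gtrsim1$ where $|\delta|\ge L^2$. So \eqref{c2}, \eqref{e1} and \eqref{e2} give $\E(\omega)^{1/2}\ls A+\eta Z+\mathcal B$. Inserting this in Proposition~\ref{hardy}(c), we obtain
\begin{equation}\label{e3}
Z\le(2+C\eta)A+C\mathcal B,\qquad\E(\omega)^{1/2}\ls A+\mathcal B .
\end{equation}

Next we square the factored operator:
\[
\mn{\alpha^{-1/2}(\partial_tV-\alpha\Pi_\beta V)}^2=\mn{\alpha^{-1/2}\partial_tV}^2+\mn{\alpha^{1/2}\Pi_\beta V}^2-\iint\beta\,\partial_t|\Pi V|^2\,dt\,dX .
\]
Integrating by parts in $t$, we see that the last term, with its sign, is $\iint|\Pi V|^2d\beta\,dX+O(\mathcal B^2)$. By \eqref{proj} and \eqref{dbeta}, this integral is at least $\frac12\iint\omega^2d\beta\,dX$. On the other hand,
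\[
\partial_tV-\alpha\Pi_\beta V=U\partial_tk+kG+k(\Pi_{\tf}U-\alpha\Pi_\beta U)+\alpha(k\Pi_\beta U-\Pi_\beta V).
\]
After multiplication by $\alpha^{-1/2}$, the last two terms have norms $O(\theta A+\eta Z+A_m)$, by \eqref{c1}, \eqref{c3}, \eqref{e1} and \eqref{e2}. The same bound lets us replace $\Pi_\beta V$ by $k\Pi_\beta U$ in the square. Hence
\begin{align*}
A&\le(\tfrac12-\eps)Z+\mn{\alpha^{-1/2}kG}+C(\theta A+\eta Z+A_m+\mathcal B)\\
&\le\big(1-2\eps+C\theta+C\eta+C(T/\theta)^{1/2}\big)A+\mn{\alpha^{-1/2}kG}+C\mathcal B .
\end{align*}
We now fix $\theta$ and $\eta$ so that $C\theta+C\eta\le\eps$. From here on constants may depend on them. For small $T$ we conclude that $A\ls\mn{\alpha^{-1/2}kG}+\mathcal B$.

In $D$ we have $k^2/d\ge k_1^2/\lambda$, and outside $D$ we have $m_1k^2\gtrsim k_1^2/\lambda$. Therefore
\[
k_1^2\lambda^{-1}\mn u^2\ls\mn{1_Dd^{-1/2}\omega}^2+A_m^2\ls T(A+\mathcal B)^2,
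\]
by Proposition~\ref{hardy}(c) and \eqref{e3}.
\end{proof}

Since $\alpha$ can be very small, a general right hand side is not admissible in Proposition~\ref{bulk}. We correct it by duality, using a regularity estimate for the adjoint.

\begin{prop}\label{trace}
Let $u\in C_0^1((-T,T),L^2)$, $U=\W u$ and $\partial_tU+\Pi_{\tf}U=G$. For large $\lambda$,
\[
\sup_t\mn{U(t)}\le R^{26}\Big(\int\mn{G(t)}\,dt+\mn{(\alpha/d)^{1/2}U}\Big).
\]
\end{prop}

\begin{proof}
In this proof norms are taken at fixed $t$, and $\mathcal N=\mn{(\alpha/d)^{1/2}U}$. Fix $t_1$. Take a dyadic partition $\psi_0(d)+\sum_r\psi_r(d)=1$, where $\psi_0$ is supported in $d\le4d_0$, and $\psi_r$ in $[r/2,2r]$ for $r=2^jd_0$, $j\ge2$. There are $O(L)$ terms. We shall bound the squared norm of each term of $U(t_1)=\sum\Pi(\psi(d)U(t_1))$ by a constant times
\begin{equation}\label{goal}
\int\big(\mn G\mn U+R^{25}\mathcal N(\mathcal N+\mn U)+R^{-1}\mn U^2\big)\,dt .
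\end{equation}
Since $L^2\ll R$, summation then proves the proposition.

For $\psi_0$ we differentiate $\mn{\psi_0(d)U}^2$. We have $|\partial_t\psi_0(d)|\ls\alpha/d$. Also $E\ls R^4\alpha$, so $|\Pi_{\tf}U|\ls R^4\alpha U^*$ by \eqref{c1}. As $d\ls R^{21}$ on the support, we get \eqref{goal}.

For $\psi_r$, choose $\chi\in C_0^\infty(-\frac14,\frac14)$ with $\chi(0)=1$, and put
\[
\vartheta=\psi_r(d)\,\chi\Big(\frac1r\int_{t_1}^t|f'|\,ds\Big),\qquad V=\Pi(\vartheta U),\qquad Q=\Pi_{\beta(t_1)},\qquad\Lambda=R^3r^{-1/2}.
\]
Let $S$ be the support of $\vartheta(t,\cdot)$, let $S'$ be its $R$-neighborhood, and put $U_S=(1_SU^*)^*$. By Proposition~\ref{hardy}(a), $|\vartheta'|\ls1$ and $|\partial_t\vartheta|+|H_f\vartheta|\ls|f'|/r+b$. By part (b), in $S'$ we have $p=1$ and
\begin{equation}\label{onS}
m+|\beta(t)-\beta(t_1)|\ls(\Lambda/R)^2,\qquad E_0\ls\alpha^{1/2}\Lambda/R,\qquad E\ls\Lambda\alpha^{1/2}+\Lambda^2\alpha .
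\end{equation}

We replace $\alpha^{1/2}$ by the function
\[
h(t,Y)=\inf_Z\big(|f'(t,Z)|^{1/2}+\Lambda\w{Y-Z}\big).
\]
It is $\Lambda$-Lipschitz and $\Lambda\le h\le|f'|^{1/2}+\Lambda$, so it is temperate. For $Y\in S'$, Taylor's formula, \eqref{E0}, \eqref{onS} and $1/\lambda\ls m$ give
\[
|f'(Y)|\le|f'(Z)|+C\frac\Lambda R|f'(Y)|^{1/2}|Y-Z|+C\frac{\Lambda^2}{R^2}\w{Y-Z}^2 .
\]
Hence $|f'|^{1/2}\le h$ in $S'$. It follows from \eqref{E0} that, in $S'$,
\[
\alpha\ls h^2,\qquad h\ls\alpha^{1/2}+\Lambda,\qquad|h^2-\alpha|\ls\Lambda h .
\]
In particular $\mathcal M=\Lambda\mn{hU_S}\ls R^3\mathcal N+\Lambda^2\mn U$.

We have
\[
\partial_tV+\Pi_{\tf}V=\Pi(\vartheta G)+\Pi(U\partial_t\vartheta)+[\Pi_{\tf},\Pi_\vartheta]U.
\]
Estimate the commutator by \eqref{c4}. Then replace $\Pi_{\tf}V$ successively by $\alpha\Pi_\beta V$, $\alpha QV$, $h^2QV$ and $hQhV$, using \eqref{c1}, \eqref{onS} and $|\beta|\ls R^4$. Points outside $S'$ enter only through Gaussian factors $e^{-cR^2}$ times powers of $\lambda$. We obtain
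\begin{equation}\label{eqV}
\partial_tV+hQhV=G_1+G_2,\qquad\mn{G_1}\ls\mn G+\lambda^{-1}\mn U,\qquad|G_2|\ls R^4(\Lambda h+\Lambda^2h^2)U_S .
\end{equation}

Let $\chi_++\chi_-=1$, where $0\le\chi_\pm\le1$ are smooth and $\chi_\pm(y)=0$ for $\pm y\le-1$. The operators $J_\pm=\chi_\pm(rQ)$ do not depend on $t$, and $\pm QJ_\pm\ge-1/r$. We have $\mn Q\ls R^4$ and $\mn{[h,Q]}\ls R^4\Lambda$. By Fourier inversion, $\mn{[h,\psi(Q)]}\le\mn{\widehat{\psi'}}_{L^1}\mn{[h,Q]}$. Apply this to $\chi_\pm(ry)$, and to the $O(L)$ dyadic pieces of $y\chi_\pm(ry)$ that meet the spectrum. Since $Q[h,J_\pm]=[h,QJ_\pm]-[h,Q]J_\pm$, we get
\[
\mn{[h,J_\pm]}\ls rR^4\Lambda,\qquad\mn{Q[h,J_\pm]}\ls R^5\Lambda .
\]
As $|V|\ls U_S$, it follows that
\begin{align*}
\pm\re(hQhV,J_\pm V)&=\pm(QJ_\pm hV,hV)\pm\re(hV,Q[h,J_\pm]V)\\
&\ge-C\mathcal M^2-CR^5\mathcal M\mn U .
\end{align*}
Also $\mn{hJ_\pm V}\le\mn{hV}+CrR^4\Lambda\mn V$ and $r\Lambda^2=R^6$, so
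\[
|(G_2,J_\pm V)|\ls R^4\big(\mathcal M\mn U+\Lambda\mathcal M\mn{hJ_\pm V}\big)\ls R^{14}\mathcal M(\mathcal M+\mn U).
\]
Now $R^{14}\Lambda^2\le R^{-1}$, because $r\ge R^{21}$. By \eqref{eqV}, $\pm\frac d{dt}(J_\pm V,V)$ is therefore bounded above by a constant times the integrand in \eqref{goal}. Integrate over $(-T,t_1)$ for $J_+$ and over $(t_1,T)$ for $J_-$, and add. This bounds $\mn{V(t_1)}^2$ as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{semi}]
By \eqref{ww} the equation can be written
\[
\partial_tu-Fu=g_1+g_2,\qquad g_2=\lambda^{-1}\sum_j(\partial_{X_j}f)^{Wick}v_j,
\]
where $\mn{g_1}\le\mn g+C\lambda^{-2}(\mn u+\sum\mn{v_j})$. For $\varphi\in C_0^1((-T,T),L^2)$, Proposition~\ref{trace} gives
\[
\Big|\int(g_1,\varphi)\,dt\Big|\ls R^{26}\mn{g_1}\Big(\int\mn{\partial_t\varphi+F\varphi}\,dt+\mn{(\alpha/d)^{1/2}\W\varphi}\Big).
\]
By the Hahn--Banach theorem there are $u_0\in L^\infty((-T,T),L^2)$ and $G_0\in L^2((-T,T)\times\br^{2n})$ such that
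\[
\partial_tu_0-Fu_0=g_1-\W^*\big((\alpha/d)^{1/2}G_0\big),\qquad\sup_t\mn{u_0(t)}+\mn{G_0}\ls R^{26}\mn{g_1}.
\]
Since $F$ and $\alpha$ are bounded for fixed $\lambda$, we have $u_0\in H^1((-T,T),L^2)$, and the bound includes $t=\pm T$.

Apply Proposition~\ref{bulk} to $u-u_0$. Then $\mathcal B\ls R^{47}\mn{g_1}$ and $G=\Pi((\alpha/d)^{1/2}G_0)+\W g_2$. We have $k^2\le d$, and \eqref{E0} gives $|f'|^2/\alpha\ls\alpha_0+m\ls\lambda$. Therefore
\[
\mn{\alpha^{-1/2}kG}\ls\mn{G_0}+k_1\lambda^{-1/2}\sum\mn{v_j}.
\]
Since $\lambda^{1/2}/k_1\le R^2$, we obtain
\[
\mn u\ls R^{49}\mn{g_1}+T^{1/2}\sum\mn{v_j}.
\]
As $R^{49}\lambda^{-2}\le\lambda^{-1}$, the error terms in $g_1$ are absorbed for large $\lambda$. This proves Proposition~\ref{semi}, and completes the proof of Theorem~\ref{main}.
\end{proof}

\end{document}
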